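# A Relativized World with Functional Encryption but No Obfuscation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Compact functional encryption yields indistinguishability obfuscation when it resists attacks of size $2^{\lambda^\varepsilon}$. We prove that relativizing constructions cannot do with less. For every bound $2^{\lambda^{o(1)}}$, there is an oracle relative to which functional encryption for all oracle circuits achieves this level of security, while obfuscation and even witness encryption do not exist. The oracle has an instruction that runs a circuit in a world where a false statement has been given a fresh witness. The same attack gives a proof of the folklore input-length barrier for every falsifiable assumption, when the witness relation is used as a black box: a polynomial-time reduction must lose a factor $2^n/\mathrm{poly}$ on witnesses of $n$ bits.

## Introduction

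This paper concerns the amount of hardness that is needed to obfuscate programs. An indistinguishability obfuscator [3] compiles circuits in such a way that equivalent circuits of the same size become computationally indistinguishable. It can be built from compact functional encryption [1, 5], and this is the last step of the constructions from well-studied assumptions [18, 21]. That step requires subexponential security. Whether polynomial security would be enough has remained open.

The source of the requirement is visible on a small example. Given a predicate $R$ on $n$ bits and a bit $b$, consider the circuit
$$C_b(u) \;=\; b \wedge R(u).$$
Anyone who knows a solution of $R$ can recover $b$ from an obfuscation of $C_b$. If $R$ has no solution, then $C_0$ and $C_1$ are equivalent and $b$ is hidden. This is *witness encryption* [9, 10]. The usual security proofs go from $C_0$ to $C_1$ one input at a time, and thus invoke the underlying assumption $2^n$ times.

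To show that this loss is necessary, one would like an attacker that recovers $b$ when $R$ has no solution, but is of no help against the assumption. The natural plan is to imitate an efficient attacker who decrypts with a witness. This plan meets two obstacles. First, when there is no solution, the ciphertext may contain no information about $b$. Second, an attacker who holds a witness can give it away. A reduction may submit obfuscations of $u_1 \wedge R(u)$, $u_2 \wedge R(u)$ and so on, and read the witness bit by bit (compare [6]). No imitation can then produce a valid witness.

Both obstacles disappear if $R$ queries an oracle and the attacker changes witness at each call. Our attacker draws a random string $w$, *pretends* that the oracle accepts $w$, and decrypts in this imaginary world. The encryptor almost certainly did not test $w$, so the ciphertext is a legitimate one in that world. The attacker returns one bit and never uses $w$ again.

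For an oracle separation, the attack has to become an instruction of the oracle. It is then available to the encryption schemes, to the circuits placed in functional keys, and to the circuits that it runs itself. We resolve this circularity by stratifying the definition along the length of queries. The main work is to show that functional encryption survives, although ciphertexts can now be decrypted inside arbitrarily nested imaginary worlds.

### About falsifiability and the input-length barrier

An assumption is *falsifiable* if it is expressed by a game with an efficient challenger [14, 20]. The security of functional encryption is of this kind, since the challenger only compares $f(m_0)$ and $f(m_1)$ for the requested keys $f$. The challenger for obfuscation would have to decide circuit equivalence. An informal argument, which goes back to the first works on witness encryption [10, 13], says that a reduction must somehow pay for this decision. Jain and Jin [17] call this the input-length barrier and describe its necessity as folklore.

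Much effort has gone into avoiding the barrier by restricting the pairs of circuits. Liu and Zhandry [19] obtain decomposable obfuscation from polynomially secure functional encryption. Jain and Jin [17] handle circuits whose equivalence has a short proof, and Dujmovic, Hsieh, Jain and Quach [8] develop this direction under polynomial hardness. None of these results gives obfuscation for all equivalent pairs from polynomially hard falsifiable assumptions.

### Main results

Our main result is an unconditional oracle separation (theorem 3). Let $B(\lambda)=2^{\lambda^{o(1)}}$ be arbitrary. There is an oracle relative to which the following statements hold.

- There is a compact, collusion-resistant, adaptively secure public-key functional encryption scheme. Non-uniform adversaries of size $B$ have advantage at most $1/B$. Keys can be issued for all circuits, with gates for the *whole* oracle.
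- There is no witness encryption for a certain language in $\mathrm{UP}\cap\mathrm{coUP}$, and there is no indistinguishability obfuscation. This covers non-uniform schemes, imperfect correctness, and security on infinitely many parameters only.

The range of $B$ is optimal, since the transformations of [1, 5] relativize and apply at security $2^{\lambda^\varepsilon}$ for any $\varepsilon>0$. We also show that polynomially secure functional encryption does not give relativizing obfuscation for any prescribed input length $\omega(\log\lambda)$. This is again optimal, as truth tables handle inputs of length $O(\log\lambda)$.

Our second result (theorem 4) applies to all falsifiable assumptions, including interactive ones. Consider a reduction that calls the adversary $K$ times, in an experiment that tests at most $N$ candidate witnesses. Up to an error of $(2KN+1)/2^n$, whatever it achieves can be achieved without the adversary, for a relation with at most $K$ witnesses. Its calls may be adaptive and may contain malformed ciphertexts.

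Both results concern arguments that treat the witness relation as a black box. They do not exclude a construction that exploits the Boolean gates of the circuit being obfuscated.

### Related work

The closest separations are due to Garg, Mahmoody and Mohammed. They allow a primitive to process circuits containing its own gates, and we follow them in using such recursive oracles. Under complexity assumptions, they separate obfuscation from witness encryption, predicate encryption and homomorphic encryption [11], and from single-key functional encryption with short outputs [12]. Compact functional encryption lies outside these results. It does imply obfuscation when it is secure enough, so a separation has to depend on the level of security. Asharov and Segev [2] use circuits with oracle gates in the other direction, to limit the consequences of obfuscation.

Barhoush, Morimae and Movassagh [4] separate witness encryption for QMA from falsifiable assumptions, assuming a gap problem. Their theorem needs no oracle in the relation. It is restricted to non-adaptive reductions that submit honestly generated ciphertexts, and they explain that their method cannot apply to NP. On the positive side, Hair and Sahai [15] construct witness encryption for NP in the generic group model. They encode the gates of the verifier algebraically, so their scheme does not handle relations with oracle gates.

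Several of our tools are standard. Oracle separations in cryptography originate with Impagliazzo and Rudich [16], and the addition of a dedicated breaking oracle with Simon [22]. We handle non-uniform adversaries by repeating a game on a single oracle, as in the multi-instance method of [7] (see also presampling [23]). Theorem 4 follows the simulatable adversary paradigm of Gentry and Wichs [14]. What is new is the attack by fresh imaginary witnesses, together with the proof that it can be made part of the oracle without harming functional encryption.

## 1 Queries, Oracle and Trials

Oracles are length-preserving functions on bit strings. An answer shorter than its query is implicitly padded with zeros. Circuits may contain oracle gates of any positive width. We identify a circuit $C$ with its description, whose length $|C|$ is called its size. The size is at least the number of wires, so the queries made by $C$ have total length at most $|C|$.

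Until section 4 we fix two functions $\nu,n:\mathbb N\to\mathbb N$ such that:

- $\nu$ is non-decreasing and $\nu(\lambda)/\log\lambda\to\infty$,
- for every integer $d\ge1$, we have $\nu(\lambda^d)\le n(\lambda)\le\lambda$ for all large $\lambda$.

The function $n$ is the witness length that we will attack. The security of functional encryption will be
$$S=S(\lambda)=\lfloor 2^{\nu(\lambda)/12}\rfloor ,$$
which is superpolynomial. The reader may think of $\nu(\lambda)=\lfloor\log^2\lambda\rfloor$ and $n(\lambda)=\lambda$.

### 1.1 Definition of the oracle

We encode queries injectively and efficiently as non-empty strings. The encoding has linear length, and is padded so that a query is at least four times as long as all its arguments together.

**Definition 1.** A query $q$ is *well-formed* if it has one of the following shapes.

- $\mathsf{Mem}(y)$, $\mathsf{Pub}(k)$, $\mathsf{Sig}(k,z)$ or $\mathsf{Pad}(k,1^\ell)$, where $y,k,z$ are strings.
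- $\mathsf{Dec}(p,f,a,t,c,e)$, where $|p|=|a|=|t|=|e|$ and $f$ is a circuit with $|c|$ inputs.
- $\mathsf{Try}(x,C,s)$, where $C$ is a circuit with $|s|$ inputs and one output, $|x|=|s|+1$, and $|s|\ge\nu(|q|)$.

**Definition 2.** The *table* consists of the following independent, uniformly random entries. Here $i,k,p,z$ range over strings, $\ell$ over natural numbers, and $q=\mathsf{Try}(x,C,s)$ over well-formed queries.
$$\rho(i)\in\{0,1\}^{|i|+1}\qquad h(k)\in\{0,1\}^{|k|}\qquad \sigma(p,z)\in\{0,1\}^{|p|}$$
$$\pi(p,\ell)\in\{0,1\}^{\ell}\qquad \omega(q)\in\{0,1\}^{|s|}$$
We write concatenation as juxtaposition, and we put $W=\{\,i\rho(i)\mid i\in\{0,1\}^*\}$.

The set $W$ lists the strings accepted in the real world. Since imaginary worlds accept more strings, we define one oracle for each set.

**Definition 3.** The oracles $\Gamma_X$, for $X\subseteq\{0,1\}^*$, answer $0$ to ill-formed queries and satisfy the following equations.
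$$\begin{aligned}
\Gamma_X(\mathsf{Mem}(y)) &= 1 \text{ if } y\in X,\text{ and } 0\text{ otherwise}\\
\Gamma_X(\mathsf{Pub}(k)) &= h(k)\\
\Gamma_X(\mathsf{Sig}(k,z)) &= \sigma(h(k),z)\\
\Gamma_X(\mathsf{Pad}(k,1^\ell)) &= \pi(h(k),\ell)\\
\Gamma_X(\mathsf{Dec}(p,f,a,t,c,e)) &=
\begin{cases} f^{\Gamma_X}(c\oplus\pi(t,|c|)) & \text{if } a=\sigma(p,0f)\text{ and } e=\sigma(t,1pc)\\ 0&\text{otherwise}\end{cases}\\
\Gamma_X(\mathsf{Try}(x,C,s)) &= C^{\Gamma_{X\cup\{xw\}}}(w)\quad\text{where } w=\omega(\mathsf{Try}(x,C,s))
\end{aligned}$$
Our oracle is $\Gamma=\Gamma_W$.

In the last two equations, the circuit only makes queries shorter than the one being answered. The definition is therefore an induction on the length of the query, for all sets $X$ at once.

*Remark 1.* The condition $|s|\ge\nu(|q|)$ is essential. Without it, an adversary could choose a very short $y\notin W$ of odd length and request a key for $f(m)=m\wedge\mathsf{Mem}(y)$, which is constant. A few $\mathsf{Try}$ queries would then evaluate this key in a world where $y$ is accepted.

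### 1.2 Calls and audits

We read definition 3 as a recursive procedure. A *call* is a pair $(q,X)$, and its evaluation unfolds into a tree of calls. We write $Q(q,X)$ for the set of queries in this tree, including $q$. Starting from $X=W$, each call reads at most three table entries by itself. In particular, $\mathsf{Mem}$ reads at most one entry of $\rho$, and we agree that $\mathsf{Dec}$ always performs both of its comparisons. Note that $\omega(q)$ is only read by calls whose query is $q$.

**Lemma 1.** The queries strictly below the root in the tree of $(q,X)$ have total length at most $|q|/3$, counted with multiplicity.

*Proof.* The total length is divided by at least four from each level of the tree to the next. ∎

**Lemma 2.** If $X$ and $X'$ agree on every $y$ such that $\mathsf{Mem}(y)\in Q(q,X)$, then $\Gamma_{X'}(q)=\Gamma_X(q)$ and $Q(q,X')=Q(q,X)$.

*Proof.* We use induction on $|q|$. Only the queries that run a circuit need attention. The circuit and its input do not depend on $X$. We apply the induction hypothesis to its successive queries, with the sets $X$ and $X'$ for $\mathsf{Dec}$, and with $X\cup\{xw\}$ and $X'\cup\{xw\}$ for $\mathsf{Try}$. The two runs make the same queries and get the same answers. ∎

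The same query may be called in several worlds. To compare these calls, it will be convenient to evaluate every query in the real world as well.

**Definition 4.** To answer $q$ *with an audit*, we first evaluate the top-level call $(q,W)$. We then answer, with an audit, every query that occurred strictly below it, and we discard the results.

**Lemma 3.** Answering $q$ with an audit takes at most $2|q|$ calls. When it is finished, every query $q'$ that was called has been the subject of a completed top-level call $(q',W)$.

*Proof.* By induction and lemma 1, the total length of the queries is at most $\frac43|q|+2\cdot\frac13|q|=2|q|$. The second claim follows from the definition by the same induction. ∎

Audits belong to the analysis only, and do not affect the outcome of any experiment.

### 1.3 Fair trials

We now reduce statements about a fixed table to statements about a table that is revealed on demand. We put $\kappa=S^3$ and $N=2S^5$.

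**Definition 5.** A *trial* at parameter $\lambda$ is a randomized experiment that is either won or lost. It makes queries to $\Gamma$ of total length at most $S^2$, and it may read one table entry directly.

Suppose that a trial is run $\kappa$ times on the same table, with independent coins and with audits. The *history* of a run consists of the coins, the calls and the entries read in all earlier runs. The trial is *fair* if each run, conditioned on any possible history, is won with probability at most
$$\tfrac12+2N^2/2^{\nu(\lambda)}.$$

By lemma 3, the $\kappa$ runs together make at most $N$ calls and read at most $4N$ entries. Conditioned on a history, the unread entries are still independent and uniform.

**Lemma 4.** Suppose that a family of at most $2^{3S}$ fair trials is given for every large $\lambda$. For almost every table, and for all large $\lambda$, each of these trials is won with probability at most $\frac12+\frac1S$ over its coins.

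*Proof.* For $S\ge16$ we have $2N^2/2^{\nu(\lambda)}\le 8S^{10}/S^{12}\le 1/(2S)$. Let $\phi$ be the winning probability of a trial, as a function of the table. The expectation of $\phi^\kappa$ is the probability of winning all $\kappa$ runs, which is at most $(\frac12+\frac1{2S})^\kappa$. Markov's inequality gives
$$\Pr\Big[\phi>\tfrac12+\tfrac1S\Big]\le\Big(\frac{S+1}{S+2}\Big)^{\kappa}\le e^{-S^3/(S+2)}\le 2^{-S^2}.$$
The series $\sum_\lambda 2^{3S-S^2}$ converges, so the Borel–Cantelli lemma applies. ∎

## 2 Breaking Witness Encryption

Consider the language
$$L=\{\,ij \mid i\in\{0,1\}^*,\ j \text{ is the first bit of }\rho(i)\}.$$
A *witness* for $x$ is a string $u$ of length $|x|-1$ such that $\Gamma(\mathsf{Mem}(xu))=1$. Members of $L$ have exactly one witness, and other strings have none. Since exactly one of $i0$ and $i1$ lies in $L$, this language belongs to $\mathrm{UP}^\Gamma\cap\mathrm{coUP}^\Gamma$. In this section we write $n$ for $n(\lambda)$.

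**Definition 6.** A *candidate* at parameter $\lambda$ is a pair $(E,D)$ of randomized oracle circuits. Given $x\in\{0,1\}^{n+1}$ and a bit $b$, the circuit $E$ outputs a ciphertext $\zeta$. Given $x$, a string $u\in\{0,1\}^n$ and $\zeta$, the circuit $D$ outputs a bit. The *correctness* $\mathrm{cor}(E,D)$ is the probability that $D^\Gamma(x,u,E^\Gamma(x,b))=b$, where $b$ is uniform, $x$ is uniform in $L\cap\{0,1\}^{n+1}$, and $u$ is its witness.

**Definition 7.** On input $(x,\zeta)$, the *attack* draws coins $\gamma$ for $D$ and a string $s\in\{0,1\}^n$. It builds the circuit $C=D(x,\cdot,\zeta;\gamma)$ and outputs the bit $\Gamma(\mathsf{Try}(x,C,s))$. We write $\mathrm{att}(E,D)$ for the probability that it recovers a uniform bit $b$ from $E^\Gamma(x,b)$, where $x$ is uniform in $\{0,1\}^{n+1}\setminus L$.

A witness encryption scheme must have correctness noticeably above $\frac12$, while no efficient attack may do noticeably better than $\frac12$ outside $L$. The next theorem shows that there is no such gap.

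**Theorem 1.** For almost every table, every $d$ and all large $\lambda$, every candidate made of circuits of size at most $\lambda^d$ satisfies
$$\mathrm{att}(E,D)\ \ge\ \mathrm{cor}(E,D)-2/S .$$

*Proof.* As there are countably many $d$, we can fix one. The query of the attack has length polynomial in $\lambda$. It is thus well-formed for large $\lambda$, by our assumptions on $\nu$ and $n$.

To a candidate we associate the following trial. Draw $i\in\{0,1\}^n$ and two bits $j,b$. Put $x=ij$, compute $\zeta=E^\Gamma(x,b)$, and read $\rho(i)=\beta u$, where $\beta$ is a bit.

- If $\beta=j$, the trial is won when $D^\Gamma(x,u,\zeta)=b$.
- If $\beta\ne j$, it is won when the attack does *not* output $b$.

For a fixed table, the winning probability is $\frac12\mathrm{cor}(E,D)+\frac12(1-\mathrm{att}(E,D))$. For large $\lambda$, the queries have total length at most $S^2$ and there are at most $2^{3S}$ candidates. By lemma 4, it is enough to show that the trial is fair.

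We condition on a history. It has read $\rho(i)$ with probability at most $4N/2^n$ over $i$. Let us fix $i$ such that this is not the case, and let us fix $j$. Put $W^-=W\setminus\{i\rho(i)\}$. Using the coins of the trial, we define
$$\zeta^*=E^{\Gamma_{W^-}}(x,b),\qquad C^*=D(x,\cdot,\zeta^*;\gamma),\qquad z(v)=(C^*)^{\Gamma_{W^-\cup\{xv\}}}(v).$$
None of these computations depends on $\rho(i)$. Let $\alpha$ be the probability that $z(v)=b$ for an independent uniform $v\in\{0,1\}^n$. We consider the two equally likely values of $\beta$.

*Case $\beta=j$.* Here $W=W^-\cup\{xu\}$. The string $u$ is uniform and independent of $b$ and $z$, so $z(u)=b$ with probability $\alpha$. The computation of $\zeta^*$ calls $\mathsf{Mem}(xu)$ with probability at most $N/2^n$. If it does not, lemma 2 gives $\zeta=\zeta^*$, and $D$ outputs $z(u)$. The trial is won with probability at most $\alpha+N/2^n$.

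*Case $\beta\neq j$.* Let $q=\mathsf{Try}(x,C^*,s)$ and $w=\omega(q)$. Since $s$ is fresh, $q$ occurs in the history or in the computation of $\zeta^*$ with probability at most $2N/2^n$. Suppose that it does not, and condition on the coins and on the entries used to compute $\zeta^*$. Then $w$ is uniform. It is also independent of the function $z$, whose evaluation only involves queries shorter than $q$. It follows that
$$\Pr[z(w)=b]\ge\alpha-2N/2^n.$$
The computations of $\zeta^*$ and $z(w)$ are independent of $u$, so they call $\mathsf{Mem}(i\beta u)$ with probability at most $N/2^n$. If they do not, lemma 2 shows that $\zeta=\zeta^*$ and that the attack outputs $z(w)$. The trial is won with probability at most $1-\alpha+3N/2^n$.

Overall, the winning probability is at most $\frac12+6N/2^n$. Since $n\ge\nu(\lambda)$ and $N\ge3$, the trial is fair. ∎

**Corollary 1.** For almost every table, there is no indistinguishability obfuscator relative to $\Gamma$ for oracle circuits with $n(\lambda)$ inputs. This holds even if evaluation is only required to be correct with probability $2/3$ on each input, and security only for infinitely many $\lambda$.

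*Proof.* Let $E(x,b)$ obfuscate the circuit $u\mapsto b\wedge\mathsf{Mem}(xu)$, and let $D$ evaluate the result on $u$. This candidate has correctness at least $2/3$. By theorem 1, for every large $\lambda$ there is $x\notin L$ on which the attack recovers $b$ with probability at least $2/3-2/S$. For such an $x$, the two circuits have the same size and are both identically zero. ∎

## 3 Preserving Functional Encryption

We now show that the attack leaves functional encryption intact. The danger is that a key $f$ with $f(m_0)=f(m_1)$ in the real world may separate $m_0$ from $m_1$ in an imaginary one.

### 3.1 The scheme and its security game

**Definition 8.** The scheme consists of the following algorithms.

- *Setup* draws a master key $k\in\{0,1\}^\lambda$ and publishes $p=\mathsf{Pub}(k)$.
- *Key generation*, on a circuit $f$, outputs $(f,a)$ with $a=\mathsf{Sig}(k,0f)$.
- *Encryption* of $m$ draws $r\in\{0,1\}^\lambda$ and outputs $(t,c,e)$, where
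$$t=\mathsf{Pub}(r),\qquad c=m\oplus\mathsf{Pad}(r,1^{|m|}),\qquad e=\mathsf{Sig}(r,1pc).$$
- *Decryption* outputs $\mathsf{Dec}(p,f,a,t,c,e)$.

By definition 3, decryption always returns $f^\Gamma(m)$. The circuit $f$ may have any size, any number of outputs and any oracle gates. Ciphertexts have length $|m|+2\lambda$, and the encryption time is a fixed polynomial in $\lambda$ and $|m|$. The scheme is thus compact.

**Definition 9.** An *adversary* is a circuit with oracle gates, key request gates and one challenge gate. It receives $p$ and requests keys adaptively. At some point it submits two messages $m_0,m_1$ of equal length, and receives an encryption of $m_b$ for a uniform bit $b$. It may then request more keys, and it wins if it outputs $b$.

The challenger *checks* each requested circuit $f$ with $|m_0|$ inputs, by evaluating $f^\Gamma(m_0)$ and $f^\Gamma(m_1)$. Keys requested before the challenge are checked just before the ciphertext is computed. Later keys are checked just before they are issued. If the two values differ, the game is decided by a fair coin. Otherwise we denote their common value by $y_f$.

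This is the usual adaptive indistinguishability game with unbounded collusions. For a fixed oracle, it is enough to consider deterministic circuits.

### 3.2 The ideal game

Let us fix an adversary of size at most $S$. The queries of the game have total length $O(\lambda S)$, so it is a trial for large $\lambda$. Throughout this subsection we condition on a history of this trial.

**Definition 10.** The *ideal game* uses the same table and coins as the real game. The challenger draws both $k$ and $r$ at the start and reads $p=h(k)$ and $t=h(r)$. It produces the keys and the ciphertext by reading the table directly. The entries $\sigma(p,\cdot)$ and $\sigma(t,\cdot)$ are called *protected*. Such an entry is *issued* once the challenger has read it.

The queries of the adversary and of the checks are answered with audits. Three rules modify the game and its calls, at every depth.

1. The game *stops*, and is decided by a fair coin, in the following situations.
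   - At the start: if $k=r$ or $p=t$, if the history has read $h(k)$ or $h(r)$, or if $p$ or $t$ occurs in the history as the value of an entry of $h$ or as the first argument of an entry of $\sigma$ or $\pi$.
   - Later: as soon as a $\mathsf{Pub}$, $\mathsf{Sig}$ or $\mathsf{Pad}$ call has a first argument $k'$ with $h(k')\in\{p,t\}$.
2. In a $\mathsf{Dec}$ call, a comparison with a protected entry that has not been issued is declared to fail. The entry is not read.
3. If a $\mathsf{Dec}$ call with circuit $f$ and fourth argument $t$ passes both comparisons, it returns $y_f$. It does not read $\pi$ and makes no further call.

Rule 3 is well defined. The only entry $\sigma(t,\cdot)$ that is ever issued is $\sigma(t,1pc)$, so the call must contain the public key $p$ and the challenge ciphertext. Its other comparison shows that $\sigma(p,0f)$ has been issued. Hence $f$ has been checked.

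The bounds of lemmas 1 and 3 only depend on the sizes of circuits, so they still apply. The history and the ideal game together make at most $N$ calls.

**Lemma 5.** The ideal game is won with probability exactly $\frac12$.

*Proof.* Before the final comparison, $b$ is only used to form $c=m_b\oplus\pi(t,|m_b|)$. By rules 1 and 3, this entry of $\pi$ is read neither in the history nor by any call. Thus $c$ is uniform, and the view of the adversary is independent of $b$. ∎

**Definition 11.** An *accident* is one of the following events of the ideal game.

- A *stop* caused by rule 1.
- A *forgery*: a comparison declared to fail by rule 2 would have succeeded.
- A *clash*: an entry $w=\omega(q)$, with $q=\mathsf{Try}(x,C,s)$ and $|q|\ge\lambda$, is read for the first time, and $\mathsf{Mem}(xw)$ has already been called in the history or in the game.

**Lemma 6.** For large $\lambda$, the probability of an accident is at most $2N^2/2^{\nu(\lambda)}$.

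*Proof.* The history has read at most $4N$ entries, so a stop at the start has probability $O(N/2^\lambda)$.

Afterwards, the challenger uses $k$ and $r$ only through $p$ and $t$. Conditioned on $p$, $t$ and the run so far, the pair $(k,r)$ is uniform among pairs of distinct $\lambda$-bit strings whose $h$ entries no call has read. The next call thus has $k'\in\{k,r\}$ with probability at most $2/(2^\lambda-4N)$. For any other $k'$, the entry $h(k')$ is either fresh or already known to differ from $p$ and $t$. Since $N\le 2\cdot2^{5\lambda/12}$, later stops also have total probability $O(N/2^\lambda)$.

When rule 2 is applied, the entry in question has never been read. The comparison would have succeeded with probability $2^{-\lambda}$, so forgeries contribute at most $2N/2^\lambda$.

Finally, if $|q|\ge\lambda$ then $\omega(q)$ has at least $\nu(\lambda)$ bits. Each first reading causes a clash with probability at most $N/2^{\nu(\lambda)}$, so clashes contribute at most $N^2/2^{\nu(\lambda)}$. As $\nu(\lambda)\le\lambda$ and $N\to\infty$, this bound eventually exceeds the sum of the other ones. ∎

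The next lemma is the central step. A query that decrypts the challenge with the key $f$ can only appear after $f$ has been checked. We will see that the same is then true of all the queries that enclose it. Their imaginary witnesses are therefore drawn too late to affect $f$.

**Lemma 7.** Suppose that no accident occurs. Then every call $(q,X)$ of the ideal game returns $\Gamma_X(q)$. Moreover, when it returns, every query of $Q(q,X)$ has been called in the history or in the game.

*Proof.* We reason by induction on the order in which calls return. As there is no forgery, every comparison has its true outcome. If rule 3 does not apply to the call, both claims follow from the induction hypothesis for its subcalls.

Suppose now that rule 3 applies, so that $q=\mathsf{Dec}(p,f,a,t,c,e)$. Let $\tau$ be the moment at which the first check of $f$, with its audits, was finished. At that moment no call was pending, and one of the entries $\sigma(p,0f)$ and $\sigma(t,1pc)$ had not been issued yet. Let $\mathit{Old}$ be the set of queries called before $\tau$, history included. We say that a set is *neutral* if it agrees with $W$ on every $y$ such that $\mathsf{Mem}(y)\in\mathit{Old}$. We establish three facts.

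*(i) If $q'\in\mathit{Old}$ and $X'$ is neutral, then $\Gamma_{X'}(q')=\Gamma_W(q')$ and $Q(q',X')\subseteq\mathit{Old}$.*

Because of the audits, the call $(q',W)$ was completed before $\tau$. Hence $Q(q',W)\subseteq\mathit{Old}$. This is immediate if that call belongs to the history, and follows from the induction hypothesis otherwise. We conclude by lemma 2.

*(ii) The query $q$ is not in $\mathit{Old}$.*

A call to $q$ in the history would have read $\sigma(p,0f)$, and the game would have stopped. A call to $q$ in the game before $\tau$ would have presented the right value for a protected entry that was not yet issued, which is a forgery.

*(iii) The set $X$ is neutral.*

Let $(q_0,X_0),\dots,(q_J,X_J)=(q,X)$ be the stack of pending calls, starting from the top-level one. All comparisons and all answers so far have been correct. This stack is therefore a path in the true tree of $(q_0,X_0)$, and $q\in Q(q_l,X_l)$ for every $l$.

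The set $X_0=W$ is neutral. Suppose that $X_l$ is neutral, with $l<J$. Facts (i) and (ii) imply that $q_l\notin\mathit{Old}$. If $q_l$ is a $\mathsf{Dec}$ query, then $X_{l+1}=X_l$. Otherwise $q_l=\mathsf{Try}(x,C,s)$ and $X_{l+1}=X_l\cup\{xw\}$, with $w=\omega(q_l)$. Since $q_l\notin\mathit{Old}$, this entry was first read after $\tau$. We have $|q_l|\ge|q|\ge\lambda$ and there is no clash, so $\mathsf{Mem}(xw)\notin\mathit{Old}$. In both cases $X_{l+1}$ is neutral, which proves (iii).

By the induction hypothesis, the check of $f$ received correct answers. Thus $y_f=f^{\Gamma_W}(m_b)$, and the queries made in this evaluation belong to $\mathit{Old}$. Applying (i) and (iii) to each of them in turn, we obtain
$$\Gamma_X(q)=f^{\Gamma_X}(m_b)=f^{\Gamma_W}(m_b)=y_f$$
and $Q(q,X)\subseteq\{q\}\cup\mathit{Old}$. These are the two claims. ∎

### 3.3 Security and separation

**Theorem 2 (Security).** For almost every table and all large $\lambda$, every adversary of size at most $S$ wins with probability between $\frac12-\frac1S$ and $\frac12+\frac1S$.

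*Proof.* By lemma 7, the real game and the ideal game have the same outcome unless an accident occurs. Lemmas 5 and 6 then show that, conditioned on any history, the real game is won with probability within $2N^2/2^{\nu(\lambda)}$ of $\frac12$. The game is thus a fair trial, and so is the game with winning and losing exchanged. This gives at most $2^{S+2}$ trials, to which we apply lemma 4. ∎

It only remains to choose the parameters.

**Theorem 3 (Separation).**

1. For every function $B(\lambda)=2^{\lambda^{o(1)}}$, there is an oracle relative to which the scheme of definition 8 resists non-uniform adversaries of size $B$ with advantage at most $1/B$, for all large $\lambda$, while neither witness encryption for NP nor indistinguishability obfuscation exists.
2. For every function $n(\lambda)\le\lambda$ with $n(\lambda)/\log\lambda\to\infty$, there is an oracle relative to which the scheme has negligible advantage against all polynomial-size adversaries, while there is no witness encryption for $n(\lambda)$-bit witnesses and no indistinguishability obfuscation for $n(\lambda)$-bit inputs.

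*Proof.* For the first item, we take $n(\lambda)=\lambda$ and
$$\nu(\lambda)=\max_{1\le\mu\le\lambda}\big\lceil 12\log(B(\mu)+1)+\log^2\mu\big\rceil .$$
Then $\nu(\lambda)=\lambda^{o(1)}$, so the conditions of section 1 hold, and $S\ge B$.

For the second item, let $g(\lambda)=\inf_{\mu\ge\lambda}n(\mu)/\log\mu$ for $\lambda\ge2$. This function is non-decreasing and unbounded. We take $\nu(\lambda)=\lfloor\sqrt{g(\lceil\log\lambda\rceil)}\,\log\lambda\rfloor$ for $\lambda\ge4$, and $\nu(\lambda)=0$ below. This function is non-decreasing and $\nu(\lambda)/\log\lambda\to\infty$. For fixed $d$ and large $\lambda$, we have
$$\nu(\lambda^d)\le d\sqrt{g(\lambda)}\,\log\lambda\le g(\lambda)\log\lambda\le n(\lambda).$$

In both cases, almost every table satisfies theorem 1, corollary 1 and theorem 2. ∎

## 4 Arbitrary Falsifiable Assumptions

The attack does not depend on functional encryption. In this section we use it to bound the loss of a reduction from any assumption. The statement is concrete, so $n$ is now a fixed positive integer, and the notations $K$ and $N$ are local to the section.

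**Definition 12.** A *setting* is a family of oracles $O_X$, indexed by the sets $X\subseteq\{0,1\}^n$. They are all computed by one deterministic algorithm, of arbitrary complexity, that accesses $X$ through membership tests. The test itself is one of the available queries. The *cost* of a computation is the number of tests that it causes, including those made inside the oracle.

The statement under which we encrypt is "$X$ is not empty", and its witnesses are the members of $X$. A setting may contain ideal primitives, with their random tables fixed, and these primitives may evaluate circuits that have oracle gates.

**Definition 13.** A pair $(E,D)$ of randomized oracle algorithms, where $D$ outputs a bit, is *$\alpha$-correct* if for every $w\in\{0,1\}^n$ and a uniform bit $b$ we have
$$\Pr\big[D^{O_{\{w\}}}(w,E^{O_{\{w\}}}(b))=b\big]\ge\alpha .$$
An *adversary* is any function $A(\zeta,s)\in\{0,1\}$, where $s\in\{0,1\}^{3n}$ stands for its coins. Its *success* is the probability that $A(E^{O_\emptyset}(b),s)=b$.

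An assumption is given by an interactive challenger, with access to the oracle, and a threshold $\theta$. The advantage of an attacker is its probability of being accepted, minus $\theta$. A *reduction* $\mathcal R$ interacts with the challenger, queries the oracle, and makes at most $K$ calls to an adversary. It chooses both arguments of these calls freely.

We let $N$ bound the cost of $E$, and also the total cost of the challenger, of $\mathcal R$ and of $K$ runs of $D$. These are worst-case bounds, valid whatever answers are received.

**Theorem 4 (Input-length barrier).** Let $(E,D)$ be $\alpha$-correct. Suppose that, relative to $O_\emptyset$, the algorithm $\mathcal R^A$ has advantage at least $\eta$ for every adversary $A$ with success at least $\alpha-(N+1)/2^n$.

Let $\mathcal B$ be the attacker that holds strings $w_1,\dots,w_K$, runs $\mathcal R$, and answers its $j$-th distinct call $(\zeta,s)$ by running $D(w_j,\zeta)$. Repeated calls get the same answer. If the $w_j$ are independent and uniform, and $X=\{w_1,\dots,w_K\}$, then the expected advantage of $\mathcal B$ relative to $O_X$ is at least
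$$\eta-\frac{2KN+1}{2^n}.$$

*Proof.* Let $F$ be a random function that maps each pair $(\zeta,s)$ to an independent uniform string $w\in\{0,1\}^n$ and independent coins $\gamma$ for $D$. We define
$$A_F(\zeta,s)=D^{O_{\{w\}}}(w,\zeta;\gamma)\qquad\text{where }(w,\gamma)=F(\zeta,s).$$

We first show that $A_F$ is almost always successful. For a uniform $w$, a run of $E$ relative to $O_\emptyset$ tests $w$ with probability at most $N/2^n$. If it does not, it is also a run relative to $O_{\{w\}}$. The expected success of $A_F$ is therefore at least $\alpha-N/2^n$. This success is the average of $2^{3n}$ independent variables with values in $[0,1]$, one for each $s$. By Hoeffding's inequality, it falls more than $2^{-n}$ below its expectation with probability at most $\exp(-2^{n+1})\le2^{-n}$. Consequently, $\mathcal R^{A_F}$ has expected advantage at least $\eta-2^{-n}$.

We now sample $F$ on demand. This gives an experiment in which the challenger and $\mathcal R$ use $O_\emptyset$, while the $j$-th distinct call is answered by a run of $D(w_j,\cdot)$ relative to $O_{\{w_j\}}$. We say that $j$ is *exposed* if $w_j$ is tested anywhere in this experiment outside the $j$-th run of $D$.

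Let us fix $j$, all the coins, and all the strings $w_l$ with $l\ne j$. For a bit $z$, let $T_z$ be the set of strings tested when the $j$-th run is skipped and its answer is replaced by $z$. The sets $T_0$ and $T_1$ have size at most $N$, and they do not depend on $w_j$. The $j$-th run affects the rest of the experiment only through its output bit. Hence $j$ can only be exposed if $w_j\in T_0\cup T_1$. By a union bound, some index is exposed with probability at most $2KN/2^n$.

If no index is exposed, every test of the experiment receives the answer prescribed by $X=\{w_1,\dots,w_K\}$. The experiment then coincides, step by step, with the interaction of $\mathcal B$ and the challenger relative to $O_X$. The two acceptance probabilities thus differ by at most $2KN/2^n$. ∎

The running time of $\mathcal B$ is essentially that of $\mathcal R$ plus $K$ decryptions. By averaging, its strings can be fixed as advice.

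**Corollary 2.** Under the hypotheses of theorem 4, suppose that non-uniform attackers with the resources of $\mathcal B$ have advantage at most $\varepsilon$ relative to every $O_X$ with $|X|\le K$. Then
$$\eta\le\varepsilon+(2KN+1)/2^n .$$

In other words, when $K$ and $N$ are polynomial, the adversary adds at most $\mathrm{poly}/2^n$ to the advantage that can be obtained without it. Adding a constant requires $KN=\Omega(2^n)$. The same bounds hold for obfuscation, through the circuits of corollary 1.

*Remark 2.* This matches the loss of the hybrid argument up to a polynomial factor. Gentry, Lewko and Waters [13] reduce witness encryption to positional witness encryption through $2^n$ steps, each of which inspects one candidate witness. Choosing a step at random gives a reduction with a single call and advantage $\Omega(2^{-n})$.

## 5 Further Work

The main remaining question is whether the barrier holds for relations given by plain Boolean circuits, under a plausible complexity assumption. Our attack changes the set of witnesses without changing the description of the statement, and this has no direct counterpart without an oracle. Conversely, theorem 3 shows that a construction of obfuscation from polynomially secure functional encryption has to use a technique that fails on oracle gates. Arithmetization, as used in [15], is a natural candidate.

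Theorem 4 is tight for polynomial-time reductions. For reductions with constant advantage it only gives a running time of order $2^{n/2}$, and it would be interesting to determine the exact exponent.

Finally, all our queries are classical. An adversary called in superposition touches exponentially many imaginary witnesses at once, so an extension to quantum reductions would need a different simulation.
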